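# The capacity of robust watermarking is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many bits can a distribution-preserving watermark carry if it must survive every attack in a given family? We show that no algorithm can approximate this capacity to within any fixed additive error. This holds even when the generator outputs uniform bits, the key is unlimited, and the family consists of seven memoryless attacks on a finite alphabet. The same holds for the compound Gel'fand–Pinsker channel and the six-user discrete memoryless interference channel, so none of these problems has a computable single-letter characterization. In contrast, for convex attack families and renderers with a unique latent preimage, we give a single-letter formula at every key rate. It remains valid against attackers with arbitrary memory.

## 1. Problem and results

### The model

We use the finite-alphabet model of Jeon, Lee and Lim [1]. A generator consists of a context law $q(s)$, a latent law $q_{\rm lat}(u|s)$ and a renderer $q_{\rm r}(x|u,s)$. Together they induce an output law $q(x|s)$.

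The encoder sees a uniform message $M$, a uniform key $K$ and an i.i.d. context $S^n$, which are mutually independent. It chooses $U^n$, which is rendered memorylessly into $X^n$. The code must preserve the output law exactly:
$$P(x^n|s^n,m)=\prod_i q(x_i|s_i)\quad\text{for every message }m.$$

An attack is a kernel $a(y|x,s)$ applied independently at every position. The detector sees only $(Y^n,K)$. For a family $\mathcal A$ of attacks, $C(\mathcal A,R_k)$ is the supremum of message rates attainable with key rate at most $R_k+o(1)$ and error probability tending to zero uniformly over $\mathcal A$. Logarithms are to base 2.

The *regeneration attacks* of [1] are those that preserve $q(\cdot|s)$ and can be realized through the renderer. The *unique-preimage condition* (UP) says that $q_{\rm lat}$ is the only latent law inducing $q(x|s)$. The identity renderer satisfies UP and can realize every attack with outputs in $\mathcal X$.

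### Previous results

Under UP, [1] gives a single-letter capacity formula without attacks, and its proof extends to one known attack. For a family of attacks, [1] solves the scalar Gaussian case. It leaves the finite-alphabet case open, noting that the answer does not follow by simply inserting an infimum over attacks. Watermarking games with distortion constraints and unlimited key were studied in [14].

Dropping the preservation constraint gives the *compound Gel'fand–Pinsker channel*. With one component its capacity is classical [5]. Piantanida and Shamai [6] and Nair, El Gamal and Chia [7] showed that the natural extension to several components is suboptimal. The capacity has remained open.

Behind these problems lies a basic question, discussed by Körner [8]: do memoryless capacity problems always have computable characterizations? Known negative results are of two kinds.

- Certain *exact* questions are undecidable, including network-code solvability and membership in the entropic cone or its closure [9–11]. These results provide no computable gap, so they do not exclude computing capacity to any desired precision.
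- Capacity can be uncomputable for channels *with memory* [12], or with an *infinite* list of components [13].

### New results

**Theorem 1.** There is an algorithm that takes a Turing machine $\mathcal M$ and an integer $g\ge1$, and outputs an integer $R^*$ and a watermarking problem with the following properties. The context and the output are independent uniform bit strings, and the renderer is the identity. The family $\mathcal A$ consists of seven regeneration attacks with dyadic transition probabilities. Moreover:

1. If $\mathcal M$ halts, then $C(\mathcal A,R_k)=R^*$ for every $R_k\ge\log|\mathcal X|$.
2. If $\mathcal M$ does not halt, then no rate above $R^*-g$ is achievable, even with unlimited key and no preservation constraint.

**Corollary 2.** The same gap, $R^*$ versus at most $R^*-g$, can be produced for

1. the capacity of a compound Gel'fand–Pinsker channel with seven components;
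2. the largest symmetric rate of a six-user discrete memoryless interference channel.

No algorithm therefore approximates any of these capacities to within a fixed additive error. Nor can an algorithm list upper bounds that always converge to the capacity, since that would make non-halting semidecidable. In particular, there is no general formula that takes finitely many maxima and minima of entropy expressions over auxiliary variables with computable cardinality bounds.

To my knowledge, these are the first classical memoryless channel models, specified by finitely many rational numbers, whose capacity is shown to be impossible to approximate.

The situation is different for convex families.

**Theorem 3.** Suppose UP holds and $\mathcal A$ is a nonempty compact convex set of attacks. Then
$$C(\mathcal A,R_k)=\min_{a\in\mathcal A}\ \max_{p(v|s,u):\ I(V;U|S)\le R_k}\big[I(V;Y)-I(V;S)\big],\tag{1}$$
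where the joint law is $q(s)q_{\rm lat}(u|s)p(v|s,u)q_{\rm r}(x|u,s)a(y|x,s)$.

The same rates are achievable against attackers that know the code and produce $Y^n$ from $(S^n,X^n)$ in any way, provided the joint type of $(S^n,X^n,Y^n)$ approaches $\{q(s,x)a(y|x,s):a\in\mathcal A\}$ in probability.

The family of all regeneration attacks with distortion at most a given level is compact and convex. So, under UP, Theorem 3 solves the finite-alphabet compound problem for the family considered in [1].

## 2. Two cited theorems and the plan

Write $\mathbb F=\mathbb F_2$. All ranks are over $\mathbb F$, and $e_y$ denotes a unit vector.

A *permutation test* consists of words $w_1,\dots,w_r$ in finitely many symbols $\sigma_j^{\pm1}$, together with a set $\mathcal D\subseteq\{0,1\}^r$. Given permutations $\sigma_j$ of $[n]$, a point $y$ is *accepted* if $(\mathbf 1[w_iy=y])_{i\le r}\in\mathcal D$.

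**Theorem A** (Bowen–Chapman–Lubotzky–Vidick [2]; Bowen–Chapman–Vidick [3]). From a Turing machine $\mathcal M$ one can compute a permutation test and a rational $\gamma>0$ with the following properties. If $\mathcal M$ halts, then for some $n$ and some permutations every point is accepted. Otherwise, for all $n$ and all permutations, at least $\gamma n$ points are rejected.

This is the undecidability theorem behind the refutation of the Aldous–Lyons conjecture. It combines the reduction from tailored games to subgroup tests in [2] with Theorem 7.4 there, which is proved in [3]. We have replaced the challenges of a subgroup test by their conjunction. This preserves perfect strategies and can only increase the rejection probability.

**Theorem B** (Gowers–Green–Manners–Tao [4, Theorem 1.8]). Let $Z$ be a random vector over $\mathbb F$, with independent copies $Z_1,Z_2$. There is a subspace $L$ such that
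$$2H(Z\bmod L)+\dim L-H(Z)\le 11\,\big[H(Z_1+Z_2)-H(Z)\big].$$

This is the entropic polynomial Freiman–Ruzsa theorem with both variables equal to $Z$. The left side is twice the Ruzsa distance from $Z$ to the uniform law on $L$.

**Plan.** We make the $n$ positions of a code play the role of the $n$ points of a permutation test. Section 3 expresses the test as two rank conditions on one permutation matrix. Section 4 shows that three entropy constraints force an arbitrary code to be nearly linear, and that a random-erasure constraint forces its matrix to be nearly a permutation. All losses are linear, with constants independent of $n$. Sections 5 and 6 turn these constraints into attacks.

## 3. From halting to a permutation matrix

A matrix with $d$ columns acts on $(\mathbb F^d)^n$ letter by letter. We use the same symbol for this action.

**Lemma 4.** From $\mathcal M$ one can compute a positive multiple $d$ of 4, matrices $D\in\mathbb F^{d\times d}$ and $\Phi,\Psi\in\mathbb F^{2d\times d}$, and a rational $\gamma'>0$ such that:

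(a) If $\mathcal M$ halts, there are $n_0$ and a permutation matrix $\Pi$ of size $dn_0$ with $D\Pi=\Pi D$ and $\operatorname{rk}(\Phi+\Psi\Pi)=(d-1)n_0$.

(b) Otherwise, for every $n$ and every permutation matrix $\Pi$ of size $dn$,
$$\operatorname{rk}(\Phi+\Psi\Pi)-(d-1)n+d\operatorname{rk}(D\Pi+\Pi D)\ \ge\ \gamma' n.$$

*Proof.* We use the following observation twice. If every row of a matrix has at most $t$ nonzero entries, then
$$\#\{\text{nonzero columns}\}\le t\cdot\text{rank}.\tag{2}$$
Indeed, choose rows forming a basis of the row space. Every nonzero column has a nonzero entry in one of them.

**Step 1: polynomial relations.** Take the test from Theorem A. Introduce noncommuting variables $x_j,\bar x_j$ for $\sigma_j,\sigma_j^{-1}$, so that each $w_i$ becomes a monomial. Introduce also variables $p_{ic}$ for $i\le r$ and $c\in\{0,1,2,3\}$. Consider these polynomials over $\mathbb F$:

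- (R1) $\bar x_jx_j+1$ and $x_j\bar x_j+1$;
- (R2) $p_{ic}^2+p_{ic}$ and $p_{i0}+p_{i1}+p_{i2}+p_{i3}+1$;
- (R3) $(w_i+1)p_{i0}$, and $p_{ic}w_ip_{ic}$ for $c=1,2,3$;
- (R4) $\prod_i(p_{i0}+b_i+1)$ for each $b\in\{0,1\}^r\setminus\mathcal D$.

A *partial permutation matrix* has at most one 1 in each row and column. Let $Q$ assign an $n\times n$ partial permutation matrix to each variable. Let $f(Q)$ be the matrix obtained by stacking the values of all the polynomials vertically.

Suppose $\mathcal M$ halts, and take permutations for which every point is accepted. Let $p_{i0}$ project onto the fixed points of $w_i$. Let $p_{i1},p_{i2},p_{i3}$ project onto the classes of a proper 3-colouring of the remaining cycles of $w_i$. Then $f(Q)=0$.

Suppose $\mathcal M$ does not halt, and let $Q$ be arbitrary. Let $t$ bound the number of monomials in each polynomial, and let $\ell$ be one plus the total length of the words. Call $y\in[n]$ *defective* if $f(Q)e_y\ne0$. Each monomial evaluates to a partial permutation matrix, so by (2) at most $t\operatorname{rk}f(Q)$ points are defective.

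Extend each $x_j$ to a permutation $\sigma_j$. At a nondefective point $y$, (R1) gives $x_je_y=e_{\sigma_jy}$ and $\bar x_je_y=e_{\sigma_j^{-1}y}$. Also $p_{ic}e_y\in\{0,e_y\}$. Indeed, if $p_{ic}e_y=e_z$, then (R2) gives $p_{ic}e_z=e_z$, and injectivity gives $z=y$.

Call $y$ *clean* if neither $y$ nor any point visited while applying a word $w_i(\sigma)$ to $y$ is defective. At most $\ell t\operatorname{rk}f(Q)$ points are not clean. For clean $y$ we have $w_i(Q)e_y=e_{w_i(\sigma)y}$, and there are two cases for each $i$.

- If $p_{i0}e_y=e_y$, then (R3) shows that $w_i$ fixes $y$.
- If $p_{i0}e_y=0$, then (R2) gives $p_{ic}e_y=e_y$ for some $c\ge1$, and (R3) shows that $w_i$ moves $y$.

By (R4), every clean point is accepted. Hence
$$\operatorname{rk}f(Q)\ge\gamma' n,\qquad \gamma'=\gamma/(\ell t).\tag{3}$$

**Step 2: one permutation.** Let $v$ be the number of variables and put $k=2v$. View a permutation matrix $\Pi_0$ of size $kn$ as a $k\times k$ array of $n\times n$ blocks. Let $Q(\Pi_0)$ consist of its first $v$ diagonal blocks. These are partial permutation matrices.

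Every assignment $Q$ arises in this way. It defines a partial injection of $[v]\times[n]$. Send the points where this injection is undefined into the second half of $[k]\times[n]$, and complete to a permutation.

**Step 3: linear equations.** This step is a form of Higman's linearization trick. To multiply a vector by the $u$th variable, place it in block $u$ with zeros elsewhere, apply $\Pi_0$, and read block $u$. So $f(Q(\Pi_0))z$ is computed by a fixed program with registers $A_i,B_i\in(\mathbb F^n)^k$, $1\le i\le m$, of the following form:

- $A_1=(z,0,\dots,0)$, and $B_i=\Pi_0A_i$ for every $i$;
- for $i\ge2$, each block of $A_i$ is a prescribed linear combination of $z$ and blocks of $B_1,\dots,B_{i-1}$;
- each output block is a prescribed linear combination of $z$ and blocks of $B_1,\dots,B_m$.

The program does not depend on $n$ or $\Pi_0$. Pad it so that $m$ is even, and put $d=mk$.

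Write $A=(A_i)$ and $B=(B_i)$, and regard $z$ as the first block of $A_1$. Consider the equations saying that every $A_i$ has its prescribed value and that the output is zero. They have the letterwise form $\Phi A+\Psi B=0$. After deleting dependent equations and adding trivial ones, we may assume there are $2d$ equations per letter.

The map $A\mapsto z$ is an isomorphism from $\ker(\Phi+\Psi(I_m\otimes\Pi_0))$ onto $\ker f(Q(\Pi_0))$. Therefore
$$\operatorname{rk}\big(\Phi+\Psi(I_m\otimes\Pi_0)\big)=(d-1)n+\operatorname{rk}f(Q(\Pi_0)).\tag{4}$$

**Step 4: equal copies.** Index coordinates by $(i,y)$, where $i\in[m]$ and $y\in[k]\times[n]$. Let $D$ be the shift given by $De_{(i,y)}=e_{(i+1,y)}$ for $i<m$ and $De_{(m,y)}=0$. It acts letterwise and commutes with $I_m\otimes\Pi_0$. Together with (4), this proves (a).

For (b), put $\kappa=\operatorname{rk}(D\Pi+\Pi D)$. By (2), for all but at most $2\kappa$ values of $y$, every column $(i,y)$ of $D\Pi+\Pi D$ vanishes. For such $y$,
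$$\Pi e_{(i,y)}=D^{i-1}\Pi e_{(1,y)}\qquad(1\le i\le m).$$
This vector is nonzero for $i=m$. Hence $\Pi e_{(1,y)}=e_{(1,y')}$ for some $y'$, and $\Pi e_{(i,y)}=e_{(i,y')}$ for all $i$.

Extend the injection $y\mapsto y'$ to a permutation $\Pi_0$. Then $\Pi$ and $I_m\otimes\Pi_0$ differ in at most $2m\kappa\le d\kappa$ columns. Now (3) and (4) give (b). ∎

## 4. Two rigidity lemmas

For an $N\times N$ matrix $T$, let $\Gamma_T=\{(z,Tz):z\in\mathbb F^N\}$ be its graph.

**Lemma 5 (entropy forces linearity).** Let $Z=(A,B)$ and $Z'=(A',B')$ take values in $\mathbb F^N\times\mathbb F^N$, and let $W$ be a finite random variable. Their joint law is arbitrary. Suppose
$$H(A,B'|W)\ge2N-\varepsilon,\qquad H(Z|W),\ H(Z'|W),\ H(Z+Z'|W)\le N+\varepsilon.$$
Then there is a random invertible matrix $T$ such that every linear map $\Lambda$ on $\mathbb F^{4N}$ satisfies
$$\mathbb E\dim\Lambda(\Gamma_T\times\Gamma_T)\le H(\Lambda(Z,Z')|W)+426\,\varepsilon.$$

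*Proof.* Every entropy in this proof is also conditioned on $W$, which we suppress. Put $\Sigma=Z+Z'$. Any two of $Z,Z',\Sigma$ determine the third, and $H(Z,Z')\ge2N-\varepsilon$. Hence
$$I(Z;\Sigma)\le3\varepsilon,\qquad I(Z';\Sigma)\le3\varepsilon.\tag{5}$$
Since $H(A),H(B')\ge N-\varepsilon$, it follows that
$$H(A|\Sigma)\ge N-4\varepsilon,\qquad H(B|\Sigma)=H(B'|\Sigma)\ge N-4\varepsilon.\tag{6}$$

**Step 1: a subspace.** We use the entropic Balog–Szemerédi–Gowers argument [4, 15]. Let $Z_1,Z_2$ be conditionally independent copies of $Z$ given $(W,\Sigma)$. Put $Z_i'=Z_i+\Sigma$ and $\Delta=Z_1+Z_2=Z_1'+Z_2'$. By submodularity,
$$H(\Delta)+H(\Delta,Z_1,Z_1')\le H(\Delta,Z_1)+H(\Delta,Z_1')=H(Z_1,Z_2)+H(Z_1',Z_2')\le4N+4\varepsilon.$$
Also $H(\Delta,Z_1,Z_1')=H(\Sigma)+2H(Z|\Sigma)$. Using $H(Z|\Sigma)=H(Z,Z')-H(\Sigma)$, we obtain
$$H(\Delta|\Sigma)-H(Z|\Sigma)\le4N+4\varepsilon+2H(\Sigma)-3H(Z,Z')\le9\varepsilon.$$

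Apply Theorem B to each conditional law of $Z$ given $(W,\Sigma)$, and average. We get a subspace $L$, depending on $(W,\Sigma)$, such that $\theta=H(Z\bmod L\,|\,\Sigma)$ satisfies
$$2\theta+\mathbb E\dim L\le H(Z|\Sigma)+99\varepsilon\le N+100\varepsilon.\tag{7}$$

**Step 2: a graph.** Let $\pi_1,\pi_2$ be the projections onto the two halves of $\mathbb F^N\times\mathbb F^N$. By (6), $\mathbb E\dim\pi_iL\ge N-4\varepsilon-\theta$. With (7), this gives
$$\mathbb E\dim(L\cap\ker\pi_i)\le104\varepsilon-\theta.$$

Let $L_0$ be a complement in $L$ of $(L\cap\ker\pi_1)\oplus(L\cap\ker\pi_2)$. Both projections are injective on $L_0$, so $L_0\subseteq\Gamma_T$ for some invertible $T=T(W,\Sigma)$. Therefore
$$H(Z\bmod\Gamma_T\,|\,\Sigma)\le\theta+2(104\varepsilon-\theta)\le208\varepsilon.\tag{8}$$

**Step 3: the same graph for $Z'$.** Draw $\tilde\Sigma$ from the conditional law of $\Sigma$ given $(W,Z)$, independently of $Z'$ given $(W,Z)$. From now on let $T=T(W,\tilde\Sigma)$, and write $[z]$ for $z\bmod\Gamma_T$.

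The triples $(W,Z,\tilde\Sigma)$ and $(W,Z,\Sigma)$ have the same law. So (8) gives $H([Z]\,|\,\tilde\Sigma)\le208\varepsilon$. By (5), $I(\tilde\Sigma;Z,Z')=I(\tilde\Sigma;Z)\le3\varepsilon$, and hence $H(Z,Z'|\tilde\Sigma)\ge2N-4\varepsilon$.

Given $T$, the coset $[\Sigma]$ is determined by $Z'$ and $[Z]$. Thus
$$N+\varepsilon\ge H(\Sigma|\tilde\Sigma)\ge H([\Sigma]\,|\,\tilde\Sigma)+H(Z\,|\,Z',[Z],\tilde\Sigma).$$
The last term is at least $(2N-4\varepsilon)-(N+\varepsilon)-208\varepsilon$. Hence $H([\Sigma]\,|\,\tilde\Sigma)\le214\varepsilon$, and
$$H(Z,Z'\,|\,\tilde\Sigma,[Z],[\Sigma])\ge2N-426\varepsilon.$$

Under this last conditioning, $(Z,Z')$ lies in a known coset of the $2N$-dimensional space $\Gamma_T\times\Gamma_T$. Revealing $\Lambda(Z,Z')$ leaves at most $2N-\dim\Lambda(\Gamma_T\times\Gamma_T)$ bits. Therefore
$$2N-426\varepsilon\le H(\Lambda(Z,Z'))+2N-\mathbb E\dim\Lambda(\Gamma_T\times\Gamma_T).\qquad∎$$

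**Lemma 6 (erasures force a permutation).** Let $T$ be an invertible $N\times N$ matrix. Let $\rho(G,F)$ be the rank of its submatrix with rows $G$ and columns $F$. For independent uniformly random $F,G\subseteq[N]$, there is a permutation matrix $\Pi$ with
$$\operatorname{rk}(T+\Pi)\le96\,\big(\mathbb E\rho(G,F)-N/4\big).$$

*Proof.* Choose a column set $F_0$ and disjoint row sets $G_1,G_2$, all of the same size $\nu$, such that $T_{G_1,F_0}$ and $T_{G_2,F_0}$ are both invertible. Take $\nu\ge0$ maximal.

**Step 1: $T$ is within rank $6\nu$ of a permutation.** Let $L$ be spanned by the columns in $F_0$ and the vectors $e_j$ for $j\in G_1\cup G_2$. Then $\dim L\le3\nu$.

Fix a column $i\notin F_0$. For $c=1,2$, add a combination of the columns in $F_0$ to it, to obtain a vector $u_c$ that vanishes on $G_c$. Suppose there were distinct $j_1,j_2\notin G_1\cup G_2$ with $u_1(j_1)=u_2(j_2)=1$. Adding $i,j_1,j_2$ to $F_0,G_1,G_2$ would then contradict maximality. So at least one of $u_1,u_2$ has at most one nonzero entry outside $G_1\cup G_2$.

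Thus every column of $T$ is congruent modulo $L$ to zero or to a unit vector. Let $T'$ be the matrix of these representatives. Then $\operatorname{rk}(T+T')\le3\nu$, so the columns of $T'$ include at least $N-3\nu$ distinct unit vectors. Changing the other columns gives a permutation matrix $\Pi$ with $\operatorname{rk}(T+\Pi)\le6\nu$.

**Step 2: bounding $\nu$.** For submodular $\varphi$ with $\varphi(\emptyset)=0$, and any $J\subseteq[N]$,
$$4\,\mathbb E\varphi(G)\ge\varphi(J)+\varphi(J^c)+\varphi([N]).$$
This inequality is from [16]. To prove it, average $\varphi(G)+\varphi(G\triangle J)\ge\varphi(G\cup J)+\varphi(G\setminus J)$ over $G$, and then repeat with $J^c$.

The function $\rho$ is submodular in each argument. Apply the inequality to rows with $J=G_1$ and to columns with $J=F_0$. Then $16\,\mathbb E\rho$ is at least a sum of nine ranks, which we group as follows.

- The full matrix contributes $N$.
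- The two row strips together contribute $N$, and so do the two column strips.
- The two blocks with columns $F_0^c$ together contribute at least $N-\nu$.
- The two blocks with columns $F_0$ contribute $2\nu$, because $G_2\subseteq G_1^c$.

Hence $16\,\mathbb E\rho\ge4N+\nu$. Together with Step 1, this proves the lemma. ∎

## 5. An undecidable system of entropy constraints

Take $d,D,\Phi,\Psi,\gamma'$ from Lemma 4. For one letter, let $Z=(A,B)$ and $Z'=(A',B')$ lie in $\mathbb F^d\times\mathbb F^d$. Let $\Theta$ be an independent uniform element of $\mathbb F^{2d}$, and let $\odot$ be the coordinatewise product. Define $t_j\in\mathbb F^{2d}$ and integers $h_j\le d$ as follows.

| $j$ | $t_j$ | $h_j$ |
|---|---|---|
| 0 | $0$ | $0$ |
| 1 | $Z$ | $d$ |
| 2 | $Z'$ | $d$ |
| 3 | $Z+Z'$ | $d$ |
| 4 | $(A+DA',\ B+DB')$ | $d$ |
| 5 | $\Phi A+\Psi B$ | $d-1$ |
| 6 | $\Theta\odot Z$ | $3d/4$ |

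At blocklength $n$ we use the same symbols for the length-$n$ sequences, and put $N=dn$. For fixed $\Theta$, each $t_j$ is linear in $(Z,Z')$.

For invertible $T$, let $L_j(T)=t_j(\Gamma_T\times\Gamma_T)$. Then $L_0=0$ and $L_1=L_2=L_3=\Gamma_T$. Moreover,
$$\begin{aligned}\dim L_4&=N+\operatorname{rk}(DT+TD),\\ \dim L_5&=\operatorname{rk}(\Phi+\Psi T),\\ \dim L_6&=N-|F|+\rho(G,F).\end{aligned}\tag{9}$$
Here $F$ is the set of coordinates of $A$ that $\Theta$ erases, and $G$ is the set of coordinates of $B$ that it retains. The first identity follows by reducing $(Dz,DTz)$ modulo $\Gamma_T$. The last follows by eliminating the retained coordinates of $A$.

**Proposition 7.** Put $\delta=\gamma'/(10^5d)$.

(a) If $\mathcal M$ halts, then for every multiple $n$ of $n_0$ there is a permutation matrix $\Pi$ such that $\dim L_j(\Pi)=h_jn$ for $j\le5$, and $\dim L_6(\Pi)$ is $\mathrm{Binomial}(N,3/4)$.

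(b) Suppose $\mathcal M$ does not halt. Let $(W,Z,Z')$ be any finite random variables at blocklength $n$, jointly independent of $\Theta$. If
$$H(A,B'|W)\ge2N-\varepsilon,\qquad H(t_j|W,\Theta)\le h_jn+\varepsilon\quad(1\le j\le6),$$
then $\varepsilon\ge\delta n$.

*Proof.* (a) Use the permutation of Lemma 4(a) on each group of $n_0$ letters, and apply (9). On $\Gamma_\Pi$ the $2N$ coordinates form $N$ pairs of equal bits. Each pair has a retained member with probability $3/4$, independently of the other pairs.

(b) The constraints for $j=1,2,3$ allow us to apply Lemma 5. Take $\Lambda=t_4,t_5,t_6$ in its conclusion, averaging over $\Theta$ in the last case. By (9), each of the three quantities
$$\mathbb E\operatorname{rk}(DT+TD),\qquad \mathbb E\operatorname{rk}(\Phi+\Psi T)-(d-1)n,\qquad \mathbb E\rho(G,F)-N/4$$
is at most $427\varepsilon$.

Lemma 6 gives a permutation matrix $\Pi=\Pi(T)$ with $\mathbb E\operatorname{rk}(T+\Pi)\le96\cdot427\varepsilon$. Replacing $T$ by $\Pi$ increases the first rank by at most $2\operatorname{rk}(T+\Pi)$, and the second by at most $\operatorname{rk}(T+\Pi)$. Averaging Lemma 4(b) and using $d\ge4$, we get
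$$\gamma'n\le427\,(97+193d)\,\varepsilon\le10^5d\,\varepsilon.\qquad∎$$

## 6. Proofs of Theorem 1 and Corollary 2

### The watermarking problem

The context is $S=(A,B')$, uniform on $\mathbb F^{2d}$. The output is
$$X=(B,A',P,P')\in\mathbb F^d\times\mathbb F^d\times\mathbb F^{2d}\times\mathbb F^d=\mathbb F^{5d}.$$
Its target law is uniform and independent of $S$. The renderer is the identity.

For $j=0,\dots,6$, attack $j$ draws a fresh $\Theta$ and outputs
$$Y=(P+t_j,\ \Theta,\ P'_{(j)})\in\mathbb F^{5d}.\tag{10}$$
Here $P'_{(j)}$ retains the first $h_j$ bits of $P'$ and replaces the others by fresh uniform bits. If $X$ is uniform given $S$, then so is $Y$. So all seven attacks are regeneration attacks.

### Converse

Consider any code of rate $R$ that is reliable against all seven attacks. We assume neither preservation nor a bound on the key. Put $W=(M,K)$ and $\eta=2d-R$. Since $W$ is independent of the context, $H(A,B'|W)=2N$.

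Under attack $j$, Fano's inequality gives
$$nR-o(n)\le I(W;Y^n)\le2N-H(P+t_j|W,\Theta)+h_jn.$$
Therefore
$$H(P+t_j|W,\Theta)\le h_jn+\eta n+o(n).$$
For $j=0$, this shows that $R\le2d$ and $H(P|W)\le\eta n+o(n)$. The joint law of $(W,S^n,X^n)$ is the same under every attack, so
$$H(t_j|W,\Theta)\le h_jn+2\eta n+o(n)\qquad(1\le j\le6).$$
If $\mathcal M$ does not halt, Proposition 7(b) gives $2\eta\ge\delta$. That is, $R\le2d-\delta/2$.

### Achievability

Suppose $\mathcal M$ halts, and fix $R<2d$. We may assume $n_0$ divides $n$, by leaving fewer than $n_0$ letters unmarked. Take $\Pi$ from Proposition 7(a).

Draw codewords $c(m)\in\mathbb F^{3N}$ independently and uniformly. The key is a uniform triple $(\alpha,\alpha',\beta)\in\mathbb F^N\times\mathbb F^N\times\mathbb F^{3N}$, so its rate is $5d=\log|\mathcal X|$. The encoder sets
$$B=\Pi A+\alpha,\qquad A'=\Pi^{-1}B'+\alpha',\qquad (P,P')=c(M)+\beta.$$
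Then $X^n$ is exactly uniform given $(M,S^n)$.

Both $Z$ and $Z'$ lie in cosets of $\Gamma_\Pi$ determined by the key. So $t_j$ lies in a coset of $L_j(\Pi)$ determined by $(K,\Theta)$. Under attack $j$, the detector can therefore compute $\lambda_j(c(M))$, where
$$\lambda_j(P,P')=\big(P\bmod L_j(\Pi),\ \text{the retained bits of }P'\big).$$
This linear map has rank $2N-\dim L_j+h_jn$. By Proposition 7(a), all seven ranks are at least $2N-n^{2/3}$ with probability tending to one.

The detector does not know $j$. For each $i\in\{0,\dots,6\}$, it computes the value that $\lambda_i(c(M))$ would have if the attack were $i$. It outputs the unique message whose codeword matches for at least one $i$, and declares an error if there is no unique such message.

The true codeword always matches. Any other codeword is independent of $(Y^n,K)$, so it matches for a given $i$ with probability $2^{-\operatorname{rk}\lambda_i}$. The average error under each attack is therefore at most
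$$o(1)+7\cdot2^{\,nR-2N+n^{2/3}}\longrightarrow0.$$
Some fixed codebook makes the sum of the seven errors vanish. Hence the capacity is $2d$.

### Enlarging the gap

Treat $\tau=\lceil2g/\delta\rceil$ consecutive letters as one letter. This multiplies all rates by $\tau$ and preserves the stated form of the problem. Taking $R^*=2d\tau$ proves Theorem 1. ∎

### Proof of Corollary 2

For part 1, regard (10) as a compound channel with input $X$ and state $S$ known noncausally to the encoder. The converse above applies unchanged. In the halting case, fix the key at a value that minimizes the sum of the seven errors. This gives a deterministic code without a key.

For part 2, define an interference channel as follows.

- User 1 sends $Z$ and $d$ further bits. Its receiver sees $A$ and those bits.
- User 2 sends $Z'$ and $d$ further bits. Its receiver sees $B'$ and those bits.
- Each user $j\in\{3,4,5,6\}$ sends its own pair $(P,P')$. Its receiver sees (10).

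User 1 limits the symmetric rate to $2d$. If $\mathcal M$ halts, users 1 and 2 attain rate $2d$ by sending elements of $\Gamma_\Pi$. The interference $t_j$ then lies in $L_j(\Pi)$, and the random coding argument above gives each other user every rate below $2d$.

Conversely, suppose the symmetric rate $2d-\eta$ is achievable. The users' inputs are independent, so Fano's inequality gives
$$H(A,B')\ge2N-2\eta n-o(n),\qquad H(t_j|\Theta)\le h_jn+\eta n+o(n)\quad(3\le j\le6).$$
Independence also gives $H(Z),H(Z')\le H(Z+Z')$, which supplies the constraints for $j=1,2$. If $\mathcal M$ does not halt, Proposition 7(b) with constant $W$ yields $\eta\ge\delta/2$. Enlarge the gap as before. ∎

## 7. Proof of Theorem 3

Write $\phi(V,a)=I(V;Y)-I(V;S)$. Call a finite auxiliary $V$ *feasible* if $I(V;U|S)\le R_k$.

**Converse.** We use two results of [1]. Under UP, every exactly preserving code also preserves $\prod_iq_{\rm lat}(u_i|s_i)$ for every message [1, Lemma 1]. For any renderer with output $Y$, the capacity of such latent-preserving codes is the maximum of $I(V;Y)-I(V;S)$ over feasible $V$ [1, Corollary 1]. Apply this to $q_{\rm r}$ followed by $a$, and minimize over $a$.

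**One auxiliary for all attacks.** The function $\phi$ is continuous and convex in $a$. Given feasible $V_0,V_1$ and an independent biased bit $J$, the auxiliary $(J,V_J)$ is feasible. Since $J$ is independent of $(S,U,Y)$, its payoff is the corresponding mixture of $\phi(V_0,a)$ and $\phi(V_1,a)$, for every $a$ simultaneously. Together with compactness and convexity of $\mathcal A$, these are the hypotheses of Fan's minimax theorem [17]. Hence
$$\sup_V\min_a\phi(V,a)=\min_a\sup_V\phi(V,a).$$

Fix $R>0$ below the right side of (1), and a feasible $V$ with $\min_a\phi(V,a)>R$. Choose $\hat R>I(V;S)$ with $R+\hat R<\min_aI(V;Y)$.

**Exact random codes.** Draw an i.i.d. codebook $\mathcal C=\{V^n(m,l,k)\}$ with index rates $R,\hat R,R_k$. In the *ideal law*, the three indices are uniform, and $(S^n,U^n)$ is obtained by passing the selected codeword through $p(s,u|v)$.

We have $\hat R>I(V;S)$ and $R_k+\hat R>I(V;S,U)$. By the soft-covering lemma [18], the ideal laws of $(M,K,S^n)$ and $(M,S^n,U^n)$ are therefore within expected total variation $o(1)$ of the required product laws.

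For each $(m,s^n)$, correct the two marginals of the conditional law of $(K,U^n)$ by maximal coupling, as in [1]. This makes $K$ uniform and gives $U^n$ the law $\prod_iq_{\rm lat}(u_i|s_i)$. For every codebook, the resulting conditional law of $U^n$ given $(m,k,s^n)$ is an exactly preserving encoder. Its joint law is within expected total variation $o(1)$ of the ideal one.

**Attackers that do not know the codebook.** Fix a small $\eta>0$, and measure distances between types in total variation. The detector outputs the unique $m$ for which some pair $(V^n(m,l,K),Y^n)$ has type within $\eta$ of a law of $(V,Y)$ induced by $\mathcal A$.

Let $\mathcal G(s^n,x^n)$ be the set of $y^n$ whose joint type with $(s^n,x^n)$ is within $\eta/2$ of $\{qa:a\in\mathcal A\}$. Consider any map $(s^n,x^n)\mapsto y^n$ chosen independently of $\mathcal C$. We count errors only when $y^n\in\mathcal G(s^n,x^n)$, and work under the ideal law averaged over $\mathcal C$.

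Given $(S^n,X^n)$, the letters of the true codeword are independent with laws $p(v|s_i,x_i)$. By Chebyshev's inequality, it fails the detector's test with probability $o(1)$. A codeword of another message is independent of $Y^n$. By the method of types, it passes with probability at most $2^{-n(I_\eta-o(1))}$, where $I_\eta\to\min_aI(V;Y)$ as $\eta\to0$.

For small $\eta$, the average error thus vanishes uniformly over all such maps. By the total variation bound, the same is true for the exact codes.

**Attackers that know the code.** For the exact code built from $\mathcal C$, let $e_{\mathcal C}(s^n,x^n,y^n)$ be the conditional probability, given $(s^n,x^n)$, that the detector errs when handed $y^n$. Put $\bar e=\mathbb E_{\mathcal C}\,e_{\mathcal C}$.

By exact preservation, $(S^n,X^n)$ has the same law for every codebook. Apply the previous step to the map that maximizes $\bar e$ over $\mathcal G$, with the maximum over an empty set taken as zero. This gives
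$$\mathbb E\max_{y^n\in\mathcal G(S^n,X^n)}\bar e(S^n,X^n,y^n)\to0.\tag{11}$$

We now adapt Ahlswede's elimination technique [19]. Draw $n^2$ independent codebooks, and let $\hat e$ be the average of their error functions. There are $|\mathcal Y|^n$ values of $y^n$, so Hoeffding's inequality gives, for each $(s^n,x^n)$,
$$\mathbb E\max_{y^n}|\hat e-\bar e|=O(n^{-1/2}).$$
Hence some fixed list of $n^2$ codebooks satisfies (11) with $\hat e$ in place of $\bar e$.

Use $2\log n$ further key bits to select a codebook from this list. The selection is independent of $(S^n,X^n)$, again by exact preservation. So every attacker causes error at most $o(1)+P\{Y^n\notin\mathcal G(S^n,X^n)\}$. The last probability vanishes for the attackers in the theorem, and it does so uniformly for memoryless attacks in $\mathcal A$. ∎

**Repeated regeneration.** Suppose an attacker regenerates a fixed number of times. At each position it chooses the next latent from the context and the entire earlier history at that position. Every pass must preserve the output law and meet a distortion bound. These requirements are linear constraints on the joint law of the history, so the end-to-end attacks form a polytope. Under UP, Theorem 3 therefore also gives the capacity against this multiround attacker.

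## 8. Scope

The alphabets in Theorem 1 grow with the machine $\mathcal M$. The theorem rules out a general algorithm, but it does not exhibit one channel whose capacity is a noncomputable number. It leaves open lists of two to six attacks, interference channels with two to five users, and the attack-free problem of [1] without UP.
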